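\documentclass[leqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{ThmAlpha}{Theorem}
\renewcommand{\theThmAlpha}{\Alph{ThmAlpha}}
\newtheorem{CorAlpha}[ThmAlpha]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{recollection*}{Recollection}
\newtheorem*{definition*}{Definition}
\newtheorem*{example*}{Example}
\newtheorem*{question*}{Question}
\newtheorem*{remark*}{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
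\newcommand{\cS}{\mathcal{S}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\unit}{\mathbf{1}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\App}{App}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\NP}{NP}
\newcommand{\RsHom}{\mathrm{R}\mathcal{H}om}

\begin{document}

\title{Perfect complexes on singular analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact complex space may have too few vector bundles and no Stein Zariski open subsets, so the usual constructions of perfect complexes are unavailable on it. We show that it nevertheless has enough perfect complexes: every bounded coherent complex on a compact complex space, with arbitrary singularities, is a truncation of a perfect complex with the same support. The same holds for quasi-compact separated rigid analytic spaces in characteristic zero. As applications, we classify the thick tensor ideals of perfect complexes on these spaces, prove the analogues of the Thomason--Trobaugh extension and localization theorems, and show that the singularity category is generated by sheaves on the singular locus.
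\end{abstract}

\subjclass[2020]{32C35, 14F08, 14G22, 18G80, 19E08}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Perfect complexes in algebraic geometry}
On a projective variety, every coherent sheaf is a quotient of a vector bundle. One can therefore resolve sheaves to any finite order by complexes of vector bundles, and cut out any closed subset by a Koszul complex. An insight of Thomason is that little is lost on a general scheme if one uses \emph{perfect complexes}, which are only required to be bounded complexes of vector bundles locally.

\begin{recollection*}
Let $X$ be a noetherian scheme.
\begin{enumerate}
\item Every bounded coherent complex can be approximated to arbitrary order by perfect complexes \cite[Theorem 4.1]{LN}.
\item If $Q$ is a perfect complex on an open subscheme, then $Q\oplus Q[1]$ extends to a perfect complex on $X$. This gives the localization sequence in $K$-theory \cite[5.2.2, 7.4]{TT}.
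\item Thick tensor ideals of $\Perf(X)$ correspond to specialization-closed subsets of $X$ \cite[Theorem 3.15]{Tho}. Equivalently, the Balmer spectrum of $\Perf(X)$ is $X$ \cite{Bal05}.
\end{enumerate}
\end{recollection*}

These results are proved by building perfect complexes on affine open subsets and extending them across one further affine at a time; see also \cite{BV}. The method has been adapted to algebraic spaces and to large classes of stacks \cite{Stacks,HR}. It always starts from a cover on whose members Koszul complexes exist, and along which they can be extended or pushed forward.

\subsection{Approximation on analytic spaces}
In analytic geometry such a cover is missing. A complex torus of dimension at least two without positive-dimensional proper subvarieties has no nonempty Stein Zariski open subset, and perfect complexes on small Stein open sets do not extend. Vector bundles are also scarce. They suffice on smooth compact surfaces \cite{Sch}, but Voisin found complex tori carrying coherent sheaves with no finite locally free resolution \cite{Voi}. What is left of the resolution problem is its derived form.

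\begin{question*}
Does a compact complex space have enough perfect complexes? In particular, is every closed analytic subset the support of a perfect complex?
\end{question*}

The answer is yes for manifolds, where all bounded coherent complexes are perfect, and hence for closed subspaces of manifolds. It is yes when there are enough vector bundles. It is also yes for Moishezon spaces, by Artin's algebraization theorem \cite{Art}, GAGA, and the result for algebraic spaces \cite[Tag 08HP]{Stacks}. We know of no earlier answer in general, and these cases are not exhaustive.

\begin{example*}
On Voisin's torus $T$, some coherent sheaf $F$ is not a quotient of a vector bundle. Let $X$ be the thickening of $T$ with structure sheaf the square-zero extension $\cO_T\oplus F$. Then $X$ is not Moishezon and does not have enough vector bundles. Since $\Omega^1_X|_T\cong\Omega^1_T\oplus F$ is not a quotient of a vector bundle, $X$ does not embed in any complex manifold either.
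\end{example*}

Our main result answers the question for all compact complex spaces. The proof applies equally to rigid spaces, where no properness is needed.

\begin{definition*}
In this paper, an \emph{analytic space} is either
\begin{enumerate}
\item a compact Hausdorff complex space, not necessarily reduced, or
\item a quasi-compact separated rigid analytic space over a complete, nontrivially valued non-archimedean field of characteristic zero.
\end{enumerate}
\end{definition*}

\begin{ThmAlpha}\label{thmA}
Let $X$ be an analytic space, let $M\in\D^b_{\mathrm{coh}}(X)$, and let $m$ be an integer. There is a perfect complex $P$ with $\supp P=\supp M$ and a morphism $P\to M$ that induces isomorphisms on the cohomology sheaves in all degrees greater than $m$.
\end{ThmAlpha}

The difficulty lies at the generic point of an irreducible subset $Z\subseteq X$. Local Koszul complexes along $Z$ depend on a choice of generators, and there may be no global choice, even a meromorphic one. We regard the jets of $X$ along $Z$ as algebras in the tensor category of meromorphic bundles on $Z$. Up to quasi-isomorphism, a Koszul complex depends only on a finite jet of its generators, and these jets form a homogeneous space under a \emph{unipotent} group. Taking Lie algebra cohomology over this space removes the choice, and it preserves perfectness because it is computed by a finite complex. This produces coherent complexes that are perfect at the generic point of $Z$. A noetherian induction then makes them perfect everywhere.

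\subsection{Tensor ideals, localization, and singularities}
Write $X_{\mathrm{Zar}}$ for the set of irreducible closed analytic subsets of $X$. Its closed sets are the sets $\{Z\mid Z\subseteq Y\}$, for $Y$ closed analytic. This is the analytic Zariski topology with generic points added.

\begin{ThmAlpha}\label{thmB}
Let $X$ be an analytic space. Every closed analytic subset of $X$ is the support of a perfect complex. Support induces a bijection between the thick tensor ideals of $\Perf(X)$ and the specialization-closed subsets of $X_{\mathrm{Zar}}$, and a homeomorphism
\[
X_{\mathrm{Zar}}\cong\Spc\Perf(X).
\]
\end{ThmAlpha}

For a closed analytic subset $Y$, the category $\Perf(X\setminus Y)$ is too large to be a localization of $\Perf(X)$. Already for $X=\mathbb{P}^1$ and $Y=\{\infty\}$, it sees entire functions where the localization sees polynomials. We therefore let
\[
\Perf(X,*Y)\subseteq\D^b_{\mathrm{coh}}(X)/\D^b_{\mathrm{coh},Y}(X)
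\]
be the full subcategory of complexes that are perfect on $X\setminus Y$. These are the perfect complexes on the complement which are meromorphic along $Y$.

\begin{ThmAlpha}\label{thmC}
Let $Y$ be a closed analytic subset of an analytic space $X$. The functor
\[
\Perf(X)/\Perf_Y(X)\to\Perf(X,*Y)
\]
is fully faithful. An object lies in its essential image if and only if its class in $K_0$ comes from $K_0(\Perf(X))$, and in particular $Q\oplus Q[1]$ always does. There is a fiber sequence of nonconnective $K$-theory spectra
\[
K(\Perf_Y(X))\to K(\Perf(X))\to K(\Perf(X,*Y)).
\]
\end{ThmAlpha}

Orlov proved the following for schemes with enough vector bundles \cite[Lemma 2.6, Proposition 2.7]{Orl}. His proof uses global locally free resolutions, which is exactly what fails in Voisin's example.

\begin{CorAlpha}\label{corD}
Let $X$ be an analytic space and $Y$ a closed analytic subset containing its singular locus. Then
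\[
\D^b_{\mathrm{coh},Y}(X)/\Perf_Y(X)\to\D^b_{\mathrm{coh}}(X)/\Perf(X)
\]
is fully faithful, and every object of the target is a direct summand of an object in its image.
\end{CorAlpha}

\begin{remark*}
Characteristic zero is used only in Section~\ref{sec:koszul}. We make no claim about rigid spaces in positive characteristic, or about approximation of unbounded complexes.
\end{remark*}

\subsection{Overview}
Section~\ref{sec:rec} collects the facts about coherent sheaves that we need. Section~\ref{sec:prelim} treats the formal properties of approximation and proves the extension theorem that drives the induction. The central construction is in Section~\ref{sec:koszul}, which is purely algebraic and independent of the two preceding sections. Theorem~\ref{thmA} is proved in Section~\ref{sec:approx}, and the remaining results in Section~\ref{sec:apps}.

\subsection{Conventions}
From now on $X$ is an analytic space. Points of rigid spaces are classical points. A \emph{closed subset} is a closed analytic subset. It carries the reduced structure, and $I_Z$ denotes the ideal of $Z$.

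We write $\D(X)=\D^b_{\mathrm{coh}}(X)$ for the full subcategory of the derived category of $\cO_X$-modules on the complexes with bounded coherent cohomology. A subscript $Z$ means support in $Z$. Indexing is cohomological, and $\D^{\le m}(X)\subseteq\D(X)$ consists of the complexes with no cohomology above degree $m$. Tensor products in derived categories are derived. For a noetherian ring $A$ we put $\D_{\mathrm{sg}}(A)=\D^b(\operatorname{mod}A)/\Perf(A)$.

\section{Recollections on Coherent Sheaves}\label{sec:rec}

\subsection{Finiteness and charts}
For the following standard facts see \cite{GR79,GR84,Fri} in the complex case and \cite{BGR,Con} in the rigid case.

\begin{recollection}\label{rec:finite}
The category $\Coh(X)$ is noetherian, and closed subsets satisfy the descending chain condition. A coherent sheaf supported in $Z$ is killed by a power of $I_Z$. A proper closed subset of an irreducible space contains no nonempty open subspace, and a nonempty reduced space has a regular point. The local rings of $X$ are noetherian, and their dimensions are bounded by some integer $d$. There is an integer $c$ such that $H^p(X,F)=0$ for all coherent $F$ and all $p>c$. We fix such $c$ and $d$.
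\end{recollection}

\begin{recollection}\label{rec:charts}
We fix a finite family of \emph{charts} $K\subseteq X$. In the rigid case these form an admissible affinoid cover. In the complex case they are intersections of local models with closed polydiscs, chosen so that their interiors cover $X$.

The ring $A=\Gamma(K,\cO_X)$ is noetherian, by Frisch's theorem in the complex case. Its maximal ideals are the points $x\in K$, and $A_x\to\cO_{X,x}$ is faithfully flat, so $\dim A\le d$. Coherent sheaves near $K$ correspond to finite $A$-modules and have no higher cohomology on $K$. Hence $M\mapsto M_A=\mathrm{R}\Gamma(K,M)$ is a $t$-exact functor $\D(X)\to\D^b(\operatorname{mod}A)$. It is compatible with $\RsHom$ and with tensoring by perfect complexes. A morphism of coherent sheaves vanishes if it vanishes on every chart. We often refer to a chart by its ring.
\end{recollection}

\subsection{The non-perfect locus}
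For $Q\in\D(X)$, let $\NP(Q)$ be the set of points $x$ at which $Q_x$ is not perfect over $\cO_{X,x}$.

\begin{lemma}\label{lem:np}
Let $Q\in\D(X)$.
\begin{enumerate}
\item The set $\NP(Q)$ is closed. It is empty if and only if $Q$ is perfect.
\item Let $z$ be a regular point of a closed subset $Z$. If the localization of $Q_z$ at the prime ideal $I_{Z,z}$ is perfect, then $Z\not\subseteq\NP(Q)$.
\item If $\NP(Q)\subseteq Y$, then on every chart the identity of $Q_A$ in $\D_{\mathrm{sg}}(A)$ is killed by a power of $(I_Y)_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $Q$ has no cohomology below degree $a$, and put $b=a-d$. On a chart, choose a bounded above resolution $F$ of $Q_A$ by finite free modules, and set
\[
S=\coker(F^{b-1}\to F^b),\qquad E=\coker\bigl(S^\vee\otimes_AS\to\End_A(S)\bigr).
\]
The part of $F$ in degrees $\ge b-1$ begins a free resolution of $Q$ on a neighborhood $U$ of the chart, where in the rigid case $U$ is the chart itself. The modules $S$ and $E$ spread out to coherent sheaves on $U$.

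Let $x\in U$ and let $\mathfrak p$ be a prime of $\cO_{X,x}$. By the Auslander--Buchsbaum formula, $Q_{\mathfrak p}$ is perfect if and only if $S_{\mathfrak p}$ is free. This holds if and only if $E_{\mathfrak p}=0$. In particular $\NP(Q)\cap U=\supp E$, which gives (1).

In the situation of (2), the stalk $E_z$ is killed by a germ whose restriction to $Z$ is nonzero. As $Z$ is reduced, this germ is invertible at points of $Z$ arbitrarily close to $z$, and these points are not in $\NP(Q)$.

For (3), the module $E$ is killed by a power of $(I_Y)_A$. It is the quotient of $\End_A(S)$ by the maps that factor through a projective module, and $Q_A\cong S[-b]$ in $\D_{\mathrm{sg}}(A)$.
\end{proof}

\subsection{Locally vanishing morphisms}
We use the following form of the ghost lemma.

\begin{lemma}\label{lem:ghost}
Let $Q_{c+1}\to\dots\to Q_1\to Q_0$ be morphisms in $\D(X)$ and let $C\in\D(X)$. Suppose that, on each chart, each of these morphisms induces zero on $\Hom(-,C_A[-p])$ for $0\le p\le c$. Then $\Hom(Q_0,C)\to\Hom(Q_{c+1},C)$ is zero.
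\end{lemma}

\begin{proof}
The local-to-global spectral sequence gives $\Hom(Q,C)$ a filtration, natural in $Q$, whose graded pieces are subquotients of $H^p(X,\mathcal{E}xt^{-p}(Q,C))$ for $0\le p\le c$. Each of the $c+1$ morphisms induces zero on these sheaves, and so raises the filtration by one.
\end{proof}

\section{Preliminaries on Approximation and Extension}\label{sec:prelim}

The purpose of this section is to reduce Theorem~\ref{thmA} to a statement at generic points.

\subsection{Approximable complexes}

\begin{definition}
Let $Z$ be closed and $M\in\D_Z(X)$. An \emph{$m$-approximation of $M$ on $Z$} is a morphism $P\to M$ with $P\in\Perf_Z(X)$ and with cone in $\D^{\le m}(X)$. We write $\App_Z\subseteq\D_Z(X)$ for the full subcategory of objects that have an $m$-approximation on $Z$ for every $m$.
\end{definition}

Clearly $\Perf_Z(X)\subseteq\App_Z$, and $\App_Y\subseteq\App_Z$ when $Y\subseteq Z$.

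\begin{lemma}\label{lem:closure}
\leavevmode
\begin{enumerate}
\item If $P$ is perfect, then $\Hom(P,\D^{\le m}(X))=0$ for $m\ll0$.
\item Let $M'\to M\to M''\to M'[1]$ be a triangle in $\D_Z(X)$. If $M'\in\App_Z$ and $M''$ has an $m$-approximation on $Z$, then $M$ has one too.
\item The subcategory $\App_Z$ is thick.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\Hom(P,C)=H^0(X,P^\vee\otimes C)$, since $P^\vee$ has finite Tor-amplitude and the coherent cohomological dimension is finite.

For (2), let $P''\to M''$ be an $m$-approximation. By (1), there is an $m'$-approximation $P'\to M'$ with $m'\le m$ such that $P''\to M''\to M'[1]$ lifts to $P'[1]$. Let $P$ be the fiber of the lift. The $3\times3$ lemma gives a morphism $P\to M$ whose cone is an extension of the two given cones.

By (2), the subcategory $\App_Z$ is triangulated. Suppose that $M\oplus M'\in\App_Z$. The cone of the endomorphism $0\oplus\mathrm{id}$ is $M\oplus M[1]$. Taking cones of the maps
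\[
M[2k+2]\oplus M[2k+1]\to M\oplus M[2k+1]
\]
that identify the second summands and are zero on the first, we find $M\oplus M[2k+1]\in\App_Z$ for all $k\ge0$. The projection from this object to $M$ has cone $M[2k+2]$. For large $k$, the zero complex is an $m$-approximation of this cone, so (2) applies.
\end{proof}

\begin{lemma}\label{lem:depth}
Let $Y\subseteq Z$ be closed subsets with $\App_Y=\D_Y(X)$. Let $C\in\D_Z(X)$, and suppose that $H^i(C)$ is supported in $Y$ for all $i>m$. Then $C$ has an $(m+d)$-approximation on $Z$.
\end{lemma}

\begin{proof}
We use induction on an integer $t$ with $C\in\D^{\le t}(X)$. If $t\le m+d$, the zero complex will do. Otherwise, consider the natural morphisms
\[
T_n=\tau^{\le t}\RsHom(\cO_X/I_Y^n,C)\to C,\qquad T_n\in\D_Y(X).
\]
On a chart put $I=(I_Y)_A$ and $U=\Spec A\setminus V(I)$. The colimit of the groups $H^t((T_n)_A)$ is the local cohomology $H^t_I(C_A)$, and there is an exact sequence
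\[
H^t_I(C_A)\to H^t(C_A)\to H^t(U,C_A).
\]
The restriction of $C_A$ to $U$ has no cohomology sheaves above degree $m$, and $\dim U\le d$. Hence the last group vanishes.

Since there are finitely many charts and $H^t(C_A)$ is finitely generated, $H^t(T_n)\to H^t(C)$ is surjective for large $n$. The cone of $T_n\to C$ then lies in $\D^{\le t-1}(X)$ and agrees with $C$ outside $Y$. Apply the inductive hypothesis to the cone, and then Lemma~\ref{lem:closure}(2).
\end{proof}

\subsection{Extension across a closed subset}
The main result of this section is the following.

\begin{theorem}\label{thm:extension}
Let $Y$ be a closed subset with $\App_Y=\D_Y(X)$, and let $Q\in\D(X)$ satisfy $\NP(Q)\subseteq Y$. Then $Q\oplus Q[1]$ is isomorphic in $\D(X)/\D_Y(X)$ to a perfect complex.
\end{theorem}

\begin{remark}
The passage from $Q$ to $Q\oplus Q[1]$ goes back to \cite{TT}. The statement is modeled on Efimov's theorem that a dualizable extension of two compactly generated categories is compactly generated \cite{Efi}. We give a direct proof for bounded complexes, in which the following notion plays the role of his compact morphisms.
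\end{remark}

\begin{definition}
A morphism $v$ in $\D(X)$ is \emph{small} if there is an integer $m$ such that $v$ induces zero on $\Hom(-,C)$ for every $C\in\D^{\le m}(X)$.
\end{definition}

The composite of a small morphism with any other morphism is small.

\begin{lemma}\label{lem:small}
Under the hypotheses of Theorem~\ref{thm:extension}, there is a small morphism $Q_1\to Q$ with cone in $\D_Y(X)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:closure}(1), the map $\cO_X\to\cO_Y$ lifts to a sufficiently good approximation $G\to\cO_Y$ on $Y$. Let $f\colon J\to\cO_X$ be the fiber of the lift $\cO_X\to G$. Then $J$ is perfect, $f$ is an isomorphism outside $Y$, and $f$ factors through $I_Y$.

We claim that for large $k$, the morphism $f^{\otimes k}\otimes Q$ factors through a perfect complex on each chart. Fix a chart and put $I=(I_Y)_A$. By Lemma~\ref{lem:np}(3), there are generators $g_1,\dots,g_l$ of a power of $I$ that act as zero on $Q_A$ in $\D_{\mathrm{sg}}(A)$. Then $Q_A$ is a direct summand, in $\D_{\mathrm{sg}}(A)$, of
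\[
T=Q_A\otimes\mathrm{Kos}(g_1,\dots,g_l).
\]
The complex $E=\mathrm{R}\!\Hom_A(T,T)$ is bounded below with $I$-power torsion cohomology. Thus it agrees with its local cohomology along $I$, which means that $\varinjlim_k\Hom(I^k,E[i])=0$ for all $i$. So the unit $A\to E$ vanishes on $I^k$ for large $k$. As $f_A^{\otimes k}$ factors through $I^k$, adjunction gives $f_A^{\otimes k}\otimes T=0$. By naturality, $f_A^{\otimes k}\otimes Q_A$ is zero in $\D_{\mathrm{sg}}(A)$. This proves the claim.

Fix such a $k$. The morphism $v=f^{\otimes k(c+1)}\otimes Q$ has cone in $\D_Y(X)$. It is the composite of the morphisms $J^{\otimes ki}\otimes f^{\otimes k}\otimes Q$ for $0\le i\le c$, and each of them factors through a perfect complex on each chart. Only finitely many perfect complexes occur in this way. So there is an $m$ such that none of them has a nonzero map to $C_A[-p]$, for any $C\in\D^{\le m}(X)$ and $0\le p\le c$. By Lemma~\ref{lem:ghost}, $v$ is small.
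\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
Applying Lemma~\ref{lem:small} twice gives small morphisms
\[
Q_2\xrightarrow{u}Q_1\xrightarrow{v}Q
\]
with cones in $\D_Y(X)$. Let $g\colon Q\to T$ be the cone of $vu$, so that $T\in\D_Y(X)$. Choose $m$ witnessing the smallness of $v$, and choose an $m$-approximation $\pi\colon G\to T$ on $Y$. The composite of $gv$ with $T\to\cone(\pi)$ vanishes, so $gv=\pi h$ for some $h\colon Q_1\to G$.

Let $\alpha\colon Q_3\to Q_1$ be the fiber of $h$. Then $gv\alpha=0$, so $v\alpha=vu\beta'$ for some $\beta'\colon Q_3\to Q_2$. Put $\beta=u\beta'$. We now have two morphisms $\alpha,\beta\colon Q_3\to Q_1$ such that
\[
\cone(\alpha)\in\Perf_Y(X),\qquad\beta\text{ is small},\qquad v\alpha=v\beta.
\]
Set $P=\cone(\alpha-\beta)$. Let $x$ be a point with residue field $\kappa(x)$. For $j\gg0$, the morphism $\alpha$ induces an isomorphism on $\Hom(-,\kappa(x)[j])$, while $\beta$ induces zero. Hence
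\[
\Ext^j_{\cO_{X,x}}(P_x,\kappa(x))=\Hom(P,\kappa(x)[j])=0\qquad\text{for }j\gg0.
\]
So every stalk of $P$ is perfect, and $P$ is perfect by Lemma~\ref{lem:np}(1).

In $\D(X)/\D_Y(X)$, both $v$ and $\alpha$ are invertible, and therefore $\alpha=\beta$. In that category $P\cong Q_1\oplus Q_3[1]\cong Q\oplus Q[1]$.
\end{proof}

\begin{corollary}\label{cor:extension}
Let $Y\subseteq Z$ be closed subsets with $\App_Y=\D_Y(X)$. Every $Q\in\D_Z(X)$ with $\NP(Q)\subseteq Y$ belongs to $\App_Z$.
\end{corollary}

\begin{proof}
The theorem gives morphisms $P\leftarrow M\to Q\oplus Q[1]$ with $P$ perfect and with both cones in $\D_Y(X)\subseteq\App_Z$. All of these objects are supported in $Z$. Now use that $\App_Z$ is thick.
\end{proof}

\section{Koszul Complexes without Generators}\label{sec:koszul}

Throughout this section, $\F$ is a field of characteristic zero and $\cT$ is an essentially small $\mathbb{Q}$-linear abelian rigid symmetric monoidal category. We are given an exact faithful symmetric monoidal functor $\omega$ from $\cT$ to finite-dimensional $\F$-vector spaces.

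Objects of $\cT$ have finite length, so every object of $\Ind(\cT)$ is the union of its subobjects in $\cT$. It follows that $\omega$ extends to an exact faithful tensor functor on $\Ind(\cT)$, and that an ind-object $E$ lies in $\cT$ if and only if $\omega E$ is finite-dimensional.

\begin{definition}\label{def:formal}
A \emph{formal local algebra} in $\cT$ is a tower $\cdots\to R_2\to R_1=\unit$ of commutative algebras in $\cT$, together with a noetherian local $\F$-algebra $(B,\m)$ and compatible isomorphisms of $\F$-algebras $\omega R_n\cong B/\m^n$. A bounded complex $P$ of $R_n$-modules in $\cT$ is \emph{$\omega$-perfect} if $\omega P$ is perfect as a complex of $B$-modules.
\end{definition}

We fix a formal local algebra, and regard $R_s$-modules as $R_n$-modules for $n\ge s$.

\begin{theorem}\label{thm:algebraic}
Let $F\in\cT$, regarded as an $R_1$-module, and let $m$ be an integer. For some $n$, there are an $\omega$-perfect complex $P$ of $R_n$-modules with terms in degrees $\le0$ and a chain map $P\to F$ whose cone has no cohomology above degree $m$.
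\end{theorem}

The theorem will follow by iterating the next proposition.

\begin{proposition}\label{prop:koszul}
Let $s\ge1$. For some $n\ge s$, there are an $\omega$-perfect complex $P$ of $R_n$-modules with terms in degrees $\le0$ and a chain map $P\to R_s$ that is surjective in degree zero.
\end{proposition}

Over $B$ itself one would take a Koszul complex on generators of $\m^s$. The problem is that no choice of generators need come from $\cT$.

\subsection{Truncating the Koszul complex}
Let $V=\ker(R_{s+1}\to R_s)$, so that $\omega V=\m^s/\m^{s+1}$, and let $r=\dim\omega V$. Choose an $\F$-linear section $\varphi_0\colon\omega V\to\m^s$. Let $K$ be the Koszul complex of $\varphi_0$, with term $\bigwedge^i\omega V\otimes_\F B$ in degree $-i$. For $n>rs$, it has a subcomplex $K_{(n)}$ with terms $\bigwedge^i\omega V\otimes_\F\m^{n-is}$. The following argument is Serre's \cite[IV.A.3]{Ser}.

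\begin{lemma}\label{lem:serre}
The complex $K_{(n)}$ is acyclic for $n\gg0$.
\end{lemma}

\begin{proof}
The quotient $K_{(n)}/K_{(n+1)}$ is the weight $n$ part of the Koszul complex of $\operatorname{gr}_\m B$ on a basis of $\m^s/\m^{s+1}$. The cohomology of that Koszul complex is a finite $\operatorname{gr}_\m B$-module killed by all elements of degree $\ge s$, so it is finite-dimensional. Hence, for $n\gg0$, the inclusion $K_{(n')}\to K_{(n)}$ is a quasi-isomorphism for every $n'\ge n$.

By the Artin--Rees lemma, for $n'\gg n$ every cocycle of $K_{(n')}$ lies in $\m$ times the module of cocycles of $K_{(n)}$. Thus $H^*(K_{(n)})=\m H^*(K_{(n)})$, and Nakayama's lemma concludes the proof.
\end{proof}

Fix $n>\max(rs,s)$ for which $K_{(n)}$ is acyclic, and write $B_j=B/\m^j$.

\subsection{The space of generators}
Let $\mathbb{A}$ be the affine space over $\F$ of linear sections
\[
\varphi\colon\omega V\to\m^s/\m^n
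\]
of the projection to $\omega V$. We extend each such $\varphi$ to a $B_n$-linear surjection $\omega V\otimes B_n\to\m^s/\m^n$. Contraction with $\varphi$ defines a complex $\overline K(\varphi)$ of $B_n$-modules with terms
\[
\overline K(\varphi)^{-i}={\textstyle\bigwedge^i}\omega V\otimes_\F B_{n-is},\qquad0\le i\le r.
\]
In particular $\overline K(\varphi_0)=K/K_{(n)}$ is perfect over $B$.

Let $\Gamma$ be the algebraic group over $\F$ of $B_n$-linear automorphisms of $\omega V\otimes B_n$ that are the identity modulo $\m$. It is unipotent. It acts on $\mathbb{A}$ by $\gamma\cdot\varphi=\varphi\circ\gamma^{-1}$, and it acts $B_n$-linearly on each $\bigwedge^i\omega V\otimes B_{n-is}$ through exterior powers. In this way $\gamma$ gives an isomorphism $\overline K(\varphi)\to\overline K(\gamma\cdot\varphi)$.

The map $\varphi_0$ sends $\omega V\otimes\m B_n$ onto $\m^{s+1}/\m^n$. Hence $\gamma\mapsto\varphi_0\circ\gamma$ is an affine-linear surjection $\Gamma\to\mathbb{A}$. It follows that
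\[
\mathbb{A}\cong\Gamma/N,
\]
where $N$ is the stabilizer of $\varphi_0$. This is a unipotent group acting on the complex $\overline K(\varphi_0)$. Let $\n$ be its Lie algebra and put $q=\dim\n$.

The point $\varphi_0$ and the group $N$ need not come from $\cT$. The space $\mathbb{A}$, the Lie algebra of $\Gamma$ and the family $\overline K(\varphi)$ do, as we now spell out.

\begin{construction}\label{cons:C}
Put $\mathfrak a_j=\ker(R_n\to R_j)$, so that $\mathfrak a_s/\mathfrak a_{s+1}=V$. Define
\[
H=\ker\bigl(\unit\oplus(V^\vee\otimes\mathfrak a_s)\to V^\vee\otimes V\bigr),\qquad(t,\varphi)\mapsto(\varphi\bmod\mathfrak a_{s+1})-t\cdot\mathrm{id}_V.
\]
The first coordinate is a morphism $t\colon\unit\to H^\vee$. Let
\[
\cS=\Sym(H^\vee)/(t-1),\qquad\g=V^\vee\otimes V\otimes\mathfrak a_1.
\]
Then $\cS$ is a commutative algebra in $\Ind(\cT)$ with $\omega\cS=\F[\mathbb{A}]$. Under the commutator bracket, $\g$ is a Lie algebra in $\cT$ with $\omega\g=\operatorname{Lie}\Gamma$.

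The Lie algebra $\g$ acts on $H$ by $x\cdot(t,\varphi)=(0,-\varphi\circ x)$, and hence on $\cS$ by derivations. It acts on $\bigwedge^iV\otimes R_{n-is}$ by $R_n$-linear derivations. Contraction with the tautological morphism $\unit\to H^\vee\otimes V^\vee\otimes\mathfrak a_s$ makes
\[
\cK^{-i}=\cS\otimes{\textstyle\bigwedge^i}V\otimes R_{n-is},\qquad0\le i\le r,
\]
into a complex of $R_n$-modules with an $R_n$-linear action of $\g$.

All of these morphisms are built from multiplications, symmetries, evaluations and coevaluations. The identities they must satisfy, and the fact that they pass to the indicated subobjects and quotients, can be checked after applying the exact faithful functor $\omega$. There they hold by the discussion above.

Finally, let
\[
C=\operatorname{Tot}C^\bullet(\g,\cK),\qquad C^j(\g,\cK)={\textstyle\bigwedge^j}\g^\vee\otimes\cK,
\]
be the total Chevalley--Eilenberg complex. It is a bounded complex of $R_n$-modules in $\Ind(\cT)$.
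\end{construction}

\begin{lemma}\label{lem:shapiro}
Restriction to $\n$ and evaluation at $\varphi_0$ give $B_n$-linear quasi-isomorphisms
\[
\omega C\to\operatorname{Tot}C^\bullet(\n,\overline K(\varphi_0)),\qquad
\omega C^\bullet(\g,\cS)\otimes_\F B_s\to C^\bullet(\n,\F)\otimes_\F B_s.
\]
\end{lemma}

\begin{proof}
In characteristic zero, the Lie algebra cohomology of a rational module over a unipotent group is its rational group cohomology \cite{Hoc}. Since $\Gamma/N$ is affine, induction from $N$ to $\Gamma$ is exact, and it preserves injectives \cite[I.3.9, I.5.13]{Jan}. For a rational $N$-module $M$, restriction and evaluation therefore give a morphism of universal $\delta$-functors
\[
H^*(\operatorname{Lie}\Gamma,\operatorname{ind}_N^\Gamma M)\to H^*(\n,M).
\]
It is an isomorphism in degree zero, and hence in all degrees.

By the tensor identity,
\[
\omega\cK^{-i}=\F[\Gamma/N]\otimes\overline K(\varphi_0)^{-i}\cong\operatorname{ind}_N^\Gamma\overline K(\varphi_0)^{-i},
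\]
with counit given by evaluation at $\varphi_0$. The first map is thus a quasi-isomorphism on each column of a bounded double complex. The second is the case $M=\F$, tensored with $B_s$.
\end{proof}

\subsection{The main construction}

\begin{proof}[Proof of Proposition~\ref{prop:koszul}]
The complex $\operatorname{Tot}C^\bullet(\n,\overline K(\varphi_0))$ is finite-dimensional and lies in degrees $\le q$. It has a finite filtration by subcomplexes of $B$-modules with quotients
\[
{\textstyle\bigwedge^j}\n^\vee\otimes_\F\overline K(\varphi_0)[-j],
\]
so it is perfect over $B$. By Lemma~\ref{lem:shapiro}, $\omega C$ is perfect over $B$, and the cohomology objects of $C$ lie in $\cT$ and vanish above degree $q$.

Put $L=H^q(C^\bullet(\g,\cS))$. Since $\n$ is nilpotent, $\omega L=H^q(\n,\F)$ is one-dimensional. So $L$ is a nonzero object of $\cT$. The projection $\cK\to\cS\otimes R_s$ is a $\g$-equivariant chain map, and it induces
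\[
\varepsilon\colon H^q(C)\to L\otimes R_s.
\]
By Lemma~\ref{lem:shapiro}, $\omega\varepsilon$ is the map on $H^q$ induced by
\[
\operatorname{Tot}C^\bullet(\n,\overline K(\varphi_0))\to C^\bullet(\n,\F)\otimes B_s.
\]
This is a surjection of complexes concentrated in degrees $\le q$. Hence $\varepsilon$ is surjective.

Next we choose a quasi-isomorphic subcomplex $C'\subseteq C$ of $R_n$-modules lying in $\cT$, by descending induction on the degree. Given $C'^{\,i+1}$, take $C'^{\,i}\subseteq d^{-1}(C'^{\,i+1})$ to be a submodule in $\cT$ so large that its cocycles surject onto $H^i(C)$ and $d(C'^{\,i})=C'^{\,i+1}\cap d(C^i)$. This is possible because every $R_n$-module in $\Ind(\cT)$ is the union of its submodules in $\cT$.

Now set $P=L^\vee\otimes(\tau^{\le q}C')[q]$. This complex is $\omega$-perfect and has terms in degrees $\le0$. The required chain map is the composite
\[
P\to L^\vee\otimes H^q(C)\xrightarrow{\ \varepsilon\ }L^\vee\otimes L\otimes R_s\to R_s.\qedhere
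\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebraic}]
We construct bounded complexes $F=M_0\subseteq M_1\subseteq\cdots$, each of them a complex of $R_s$-modules in $\cT$ for some $s$, such that $M_j$ has no cohomology above degree $-j$.

Given $M_j$ over $R_s$, take $P\to R_s$ from Proposition~\ref{prop:koszul} and form the chain map
\[
G_j=P\otimes\tau^{\le-j}M_j\to R_s\otimes M_j\to M_j.
\]
Here $R_n$ acts on $G_j$ through $P$. The complex $G_j$ has terms in degrees $\le-j$. It is $\omega$-perfect, since $\omega G_j$ is built from finitely many shifts of $\omega P$. The map is surjective on $H^{-j}$, so its mapping cone $M_{j+1}$ has no cohomology above degree $-j-1$.

The complex $P_j=(M_j/F)[-1]$ is an iterated extension of $G_0,\dots,G_{j-1}$. It is therefore $\omega$-perfect, with terms in degrees $\le0$. By construction, $M_j$ is the mapping cone of a chain map $P_j\to F$. Take $j\ge-m$.
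\end{proof}

\section{The Approximation Theorem}\label{sec:approx}

\subsection{Approximation at a generic point}
Let $Z\subseteq X$ be an irreducible closed subset. A coherent sheaf on $Z$ is \emph{torsion} if its support is not all of $Z$. It is \emph{torsion-free} if it has no nonzero torsion subsheaf.

\begin{proposition}\label{prop:generic}
Let $F$ be a torsion-free coherent sheaf on $Z$ and let $m$ be an integer. There are a closed subset $Y\subsetneq Z$, a complex $Q\in\D_Z(X)$ with $\NP(Q)\subseteq Y$, and a morphism $Q\to F$ whose cone has cohomology supported in $Y$ in all degrees greater than $m$.
\end{proposition}

We first place ourselves in the setting of Section~\ref{sec:koszul}.

\begin{construction}\label{cons:jets}
Let $\cT$ be the Serre quotient of $\Coh(Z)$ by the torsion sheaves. Choose a regular point $z\in Z$, let $\F$ be the fraction field of $\cO_{Z,z}$, and put $\omega E=E_z\otimes_{\cO_{Z,z}}\F$. By Recollection~\ref{rec:finite}, $\omega E=0$ if and only if $E$ is torsion. So $\omega$ induces an exact faithful functor on $\cT$, and the tensor product descends to $\cT$.

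The map $\mathcal{H}om(E,\cO_Z)\otimes E\to\mathcal{E}nd(E)$ becomes invertible under $\omega$, and hence in $\cT$. This provides a coevaluation for $E$, whose triangle identities can be checked under $\omega$. Thus $\cT$ is rigid.

Let $W=Z\times X$, which is again an analytic space, and let $\cJ\subseteq\cO_W$ be the ideal of the graph of the inclusion $Z\subseteq X$. We identify the graph with $Z$. Through the first projection, the sheaves of principal parts
\[
R_n=\cO_W/\cJ^n
\]
are coherent $\cO_Z$-algebras, with $R_1=\cO_Z$. Let $w=(z,z)$ and let $(B,\m)$ be the localization of $\cO_{W,w}$ at the prime $\cJ_w$. This is a noetherian local $\F$-algebra.

The ring $\omega R_n$ has a nilpotent ideal generated by $\cJ_w$ with quotient $\F$. It is therefore local, and so it equals $B/\m^n$. Hence $(R_n)$ is a formal local algebra in $\cT$.
\end{construction}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
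Theorem~\ref{thm:algebraic} gives an $\omega$-perfect complex $P$ of $R_n$-modules in $\cT$, with terms in degrees $\le0$, and a chain map $P\to F$ whose cone has no cohomology above degree $m$.

We begin by lifting $P\to F$ to a chain map $L\to F$ of coherent $R_n$-modules that are torsion-free over $\cO_Z$. We use repeatedly that a map to a torsion-free sheaf is zero if it is zero in $\cT$. Put $P^1=L^1=F$, and suppose that $L^{i+1}$ has been constructed. Represent $P^i$ by a coherent sheaf $E$ on $Z$. After replacing $E$ by a subsheaf with torsion quotient, the differential $P^i\to P^{i+1}$ is given by a map of sheaves $E\to L^{i+1}$. This extends to an $R_n$-linear map $R_n\otimes E\to L^{i+1}$.

The kernel in $\cT$ of the action map $R_n\otimes E\to P^i$ is represented by a unique subsheaf $E'\subseteq R_n\otimes E$ with torsion-free quotient. It is an $R_n$-submodule, and it maps to zero in $L^{i+1}$. We set $L^i=(R_n\otimes E)/E'$. The composite of two consecutive differentials vanishes in $\cT$, so it vanishes. This gives the required bounded complex $L$.

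Regard $L$ as an object of $\D(W)$ supported on the graph. The localization of $L_w$ at $\cJ_w$ is $\omega P$, which is perfect over $B$. By Lemma~\ref{lem:np}(1),(2) applied to $W$, the set $\NP(L)$ is a proper closed subset of $Z$. The cohomology sheaves of $\cone(L\to F)$ in degrees greater than $m$ are torsion. Let $Y\subsetneq Z$ be the union of their supports with $\NP(L)$.

The second projection $p\colon W\to X$ is finite on the thickened graph defined by $\cJ^n$, and it restricts to the given embedding on $Z$. Put $Q=p_*L\in\D_Z(X)$. It comes with a morphism to $F$, whose cone is as required.

It remains to check that $\NP(Q)\subseteq Y$. For $x\in Z\setminus Y$, the complex $Q_x=L_{(x,x)}$ is perfect over $\cO_{W,(x,x)}$. This ring is flat over $\cO_{X,x}$, because $p$ is a projection. Hence $Q_x$ has finite flat dimension over $\cO_{X,x}$. Its cohomology is bounded and finitely generated, so it is perfect.
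\end{proof}

\subsection{The main result}

\begin{theorem}\label{thm:main}
For every closed subset $Z\subseteq X$ one has $\App_Z=\D_Z(X)$.
\end{theorem}

\begin{proof}
By noetherian induction, we may assume the result for all proper closed subsets of $Z$. The empty case is trivial. Every coherent sheaf supported in $Z$ has a finite filtration whose quotients are sheaves on the reduced irreducible components of $Z$. Since $\App_Z$ is triangulated, we may therefore assume that $Z$ is irreducible. Torsion sheaves on $Z$ are covered by the inductive hypothesis. So it suffices to treat a torsion-free coherent sheaf $F$ on $Z$.

Given $m$, take $Y\subsetneq Z$ and $Q\to F$ from Proposition~\ref{prop:generic}. By induction, $\App_Y=\D_Y(X)$. Corollary~\ref{cor:extension} shows that $Q\in\App_Z$. Lemma~\ref{lem:depth} shows that $\cone(Q\to F)$ has an $(m+d)$-approximation on $Z$. By Lemma~\ref{lem:closure}(2), so does $F$. As $m$ was arbitrary and $d$ does not depend on it, $F\in\App_Z$.
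\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Decreasing $m$, we may assume that all the cohomology of $M$ lies in degrees greater than $m$. Let $P\to M$ be an $(m-1)$-approximation on $\supp M$. It is an isomorphism on cohomology in degrees greater than $m$, and this forces $\supp P=\supp M$.
\end{proof}

\begin{remark}
For schemes, the induction in \cite{TT,BV,LN} runs over the members of an affine cover, and the local input is an ordinary Koszul complex. Here it runs over closed subsets, and the local input is Proposition~\ref{prop:koszul}. The graph in $Z\times X$ is needed because the formal neighborhood of $Z$ in $X$ need not retract onto $Z$. The neighborhood of the graph always does.
\end{remark}

\section{Tensor Ideals, Localization, and Singularities}\label{sec:apps}

\subsection{The Balmer spectrum}
Once perfect complexes with prescribed support exist, the classification follows Thomason's argument \cite{Tho}, with Lemma~\ref{lem:ghost} in place of induction over affines. We write $\langle Q\rangle$ for the thick tensor ideal of $\Perf(X)$ generated by $Q$.

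\begin{lemma}\label{lem:ideals}
If $P,Q\in\Perf(X)$ and $\supp P\subseteq\supp Q$, then $P\in\langle Q\rangle$.
\end{lemma}

\begin{proof}
Let $\xi\colon J\to\cO_X$ be the fiber of the coevaluation $\cO_X\to Q\otimes Q^\vee$. Then $\xi\otimes Q=0$, and $\cone(\xi^{\otimes k})\in\langle Q\rangle$ for all $k\ge1$.

A power of the annihilator of $H^*(Q)$ kills $H^*(P)$. So on each chart $\supp P_A\subseteq\supp Q_A$ in $\Spec A$. By the Hopkins--Neeman theorem \cite{Hop,Nee}, $P_A$ lies in the thick subcategory generated by $Q_A$. The objects $T$ such that $\xi_A^{\otimes k}\otimes T=0$ for some $k$ form a thick subcategory \cite[Proposition 2.12]{Bal10}. Hence there is a $k$ for which $\xi^{\otimes k}\otimes P$ vanishes on all charts.

Lemma~\ref{lem:ghost}, with $C=P$, now gives $\xi^{\otimes k(c+1)}\otimes P=0$. Thus $P$ is a direct summand of $\cone(\xi^{\otimes k(c+1)})\otimes P$.
\end{proof}

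\begin{proof}[Proof of Theorem~\ref{thmB}]
Theorem~\ref{thmA} applied to $\cO_Y$ gives a perfect complex with support $Y$. The space $X_{\mathrm{Zar}}$ is noetherian and sober, and
\[
\sigma(P)=\{Z\in X_{\mathrm{Zar}}\mid Z\subseteq\supp P\}
\]
is a support datum on $\Perf(X)$. Send a thick tensor ideal $\mathcal I$ to $\bigcup_{Q\in\mathcal I}\sigma(Q)$, and send a specialization-closed subset $S$ to $\{P\mid\sigma(P)\subseteq S\}$.

Since every closed subset is a support, $S$ is recovered from its ideal. Conversely, suppose that $\sigma(P)\subseteq\bigcup_{Q\in\mathcal I}\sigma(Q)$. The support of $P$ has finitely many irreducible components, so it lies in the support of a finite direct sum of objects of $\mathcal I$. By Lemma~\ref{lem:ideals}, $P\in\mathcal I$. The two assignments are therefore mutually inverse. A classifying support datum on a noetherian sober space identifies that space with the spectrum \cite[Theorem 5.2]{Bal05}.
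\end{proof}

\subsection{Localization and singularity categories}

\begin{lemma}\label{lem:ff}
For every closed subset $Y$, the functors
\[
\Perf(X)/\Perf_Y(X)\to\D(X)/\D_Y(X),\qquad\D_Y(X)/\Perf_Y(X)\to\D(X)/\Perf(X)
\]
are fully faithful.
\end{lemma}

\begin{proof}
By Verdier's criterion, as stated in \cite[Lemma 2.5]{Orl}, both claims follow if every morphism $P\to M$ with $P$ perfect and $M\in\D_Y(X)$ factors through an object of $\Perf_Y(X)$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:closure}(1), it factors through an $m$-approximation of $M$ on $Y$ for $m\ll0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
The functor is fully faithful by Lemma~\ref{lem:ff}. By Theorems~\ref{thm:main} and~\ref{thm:extension}, its essential image contains $Q\oplus Q[1]$ for every $Q\in\Perf(X,*Y)$. The image is thus a dense triangulated subcategory, and membership in such a subcategory is decided by the class in $K_0$ \cite[Theorem 2.1]{Tho}.

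It follows that the natural enhancements of
\[
\Perf_Y(X)\to\Perf(X)\to\Perf(X,*Y)
\]
form an exact sequence up to direct summands. Nonconnective $K$-theory takes such sequences to fiber sequences \cite{BGT}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corD}]
Full faithfulness is Lemma~\ref{lem:ff}. Every $Q\in\D(X)$ satisfies $\NP(Q)\subseteq Y$. So Theorems~\ref{thm:main} and~\ref{thm:extension} give morphisms $P\leftarrow M\to Q\oplus Q[1]$ with $P$ perfect and with both cones in $\D_Y(X)$. Modulo perfect complexes, $Q\oplus Q[1]$ is therefore an extension of two objects of $\D_Y(X)$. The essential image of a fully faithful exact functor is closed under extensions, so it contains $Q\oplus Q[1]$.
\end{proof}

\begin{remark}
Theorems~\ref{thmB} and~\ref{thmC} identify Balmer's presheaf of categories on $\Spc\Perf(X)$. It sends the complement of $Y$ to the idempotent completion of $\Perf(X,*Y)$. By \cite[Theorem D]{HZG}, these $\infty$-categories form a sheaf on $X_{\mathrm{Zar}}$. Meromorphic perfect complexes can thus be glued along analytic Zariski covers, up to direct summands, even when $X$ has no affine Zariski open subsets.
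\end{remark}

\end{document}
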